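\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\D}{{\bf D}}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\LB}{\Delta_{\p\Omega}}
\newcommand{\les}{\lesssim}

\begin{document}

\title[Liquid sheets]{Thin sheets and small data splash singularities for the Euler equation with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a flat liquid sheet with surface tension can be driven to self-intersection in finite time by an irrotational initial velocity which is arbitrarily small in $C^l$. The main step is a convergence theorem, valid in all dimensions. When the thickness of a sheet and its surface tension vanish together, the Euler flow converges to a hyperbolic mean curvature flow, even though the Rayleigh--Taylor sign condition fails.
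\end{abstract}
\maketitle

\section{Introduction}

We consider an ideal liquid which occupies a moving domain $\Omega_t$ and is surrounded by vacuum:
\begin{equation}\tag{E}
v_t+\nabla_vv=-\nabla p,\qquad \nabla\cdot v=0,\qquad x\in\Omega_t .
\end{equation}
The domain is a bounded subset of $\RR^n$ or of $(\RR/L\ZZ)^{n-1}\times\RR$, with $n\ge2$. Its boundary has mean curvature $\kappa$ and carries a surface tension $\ep^2>0$:
\begin{equation}\tag{BC}
\p\Omega_t\ \text{ moves with velocity } v,\qquad p=\ep^2\kappa\ \text{ on }\p\Omega_t .
\end{equation}

Shatah and Zeng \cite{SZ1} obtained local a priori estimates for this problem. They also identified the limit $\ep\to0$ under the Rayleigh--Taylor sign condition. Two questions lie beyond those estimates. Can a solution which starts near a stable equilibrium break down? What can be said about $\ep\to0$ when the sign condition fails? We address both for liquid sheets, and the answer to the second question gives the answer to the first.

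Suppose the liquid lies within distance $O(h)$ of a closed hypersurface and $\ep^2=h$. We prove (Theorem \ref{T:limit}) that as $h\to0$ the flow converges to a solution of the membrane equation
\begin{equation}\tag{M}
\rho\,Y_{tt}=-H\nu,\qquad \rho\,dS_t=\rho_0\,dS_0 .
\end{equation}
Here $Y(t,\cdot)$ is an immersion with unit normal $\nu$, mean curvature $H$ and area element $dS_t$, and $2h\rho$ is the thickness of the sheet. The convergence holds for every smooth solution of (M) which is initially embedded. It holds on any time interval on which that solution is smooth, up to the first moment at which the liquid touches itself. Vorticity is allowed, and no symmetry, smallness or analyticity is assumed.

We then prove (Theorem \ref{T:splash}) that, with $\ep=1$, the flat sheet $|x_n|<1$ can be given an irrotational velocity, arbitrarily small in $C^l$, which produces a splash in finite time. This equilibrium is linearly stable, and it minimizes the energy among sheets bounded by two graphs.

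Local well posedness of (E, BC) is due to Coutand and Shkoller \cite{CS1} and to Shatah and Zeng \cite{SZ2}. Ebin \cite{Eb} showed that the problem with $\ep=0$ is ill posed without the sign condition. For small localized irrotational capillary waves, global regularity was proved in deep water by Germain, Masmoudi and Shatah \cite{GMS}, Ifrim and Tataru \cite{IT}, and Ionescu and Pusateri \cite{IP}. Wang \cite{Wa} treated a flat bottom in three dimensions.

Splash singularities were discovered by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{C2}, who included surface tension in \cite{C1}; see also \cite{CS2}. Those solutions are obtained by solving backward from a self-touching configuration, so their data are far from equilibrium. More recent work concerns collapsing cavities \cite{LY} and the blow-up of vorticity in three dimensions \cite{ABC}. Hu, Luo and Yao \cite{HLY} start from a flat surface with small rotational velocity, and prove growth of the vorticity gradient for as long as the solution exists. We know of no earlier irrotational solution with surface tension which becomes singular after starting arbitrarily $C^l$-close to a stable equilibrium.

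Equations for thin sheets were derived formally by Taylor \cite{Ta}, Lee and Wang \cite{LW}, and Mehring and Sirignano \cite{MS}. Hyperbolic mean curvature flows were proposed by Yau \cite{Ya} and studied by LeFloch and Smoczyk \cite{LS}. Equation (M), with an additional gas pressure, was solved locally by Notz \cite{No}. Shao \cite{Sh} studied its long time behavior and raised the question whether equations of this type are suitable for liquid films. Theorem \ref{T:limit} shows that (M) is the correct equation for an ideal liquid in vacuum. The closest rigorous results for the Euler equation are the shallow water limits, for instance \cite{AL,MZZ}. There the fluid lies between a rigid bottom and a graph, and the sign condition holds.

Our argument rests on the following observations.

\smallskip\noindent
1) A pressure drop across the sheet accelerates it. Wherever $H\ne0$, the coefficient $-\nabla_Np$ is therefore negative, of order one, on one of the two faces. It has the opposite value on the other face, and incompressibility makes the two contributions cancel in the energy. This gives a uniform $L^2$ stability estimate.

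\smallskip\noindent
2) At the scale of the thickness the surface tension has unit strength, while $\nabla v$ and the curvature are $O(h)$. A version of the energy of \cite{SZ1} then grows by a bounded factor over the rescaled time $O(1/h)$. Interpolation between this bound and the $L^2$ estimate closes the argument.

\smallskip\noindent
3) Equation (M) offers no resistance to tangential compression. A slow compression thickens the sheet until surface tension can no longer straighten it. A very small transverse wave, aimed to arrive at that moment, is then folded into a loop.

\smallskip
The use of a high order approximate solution follows Grenier \cite{Gr}. The estimate in 1) is a modulated energy estimate in the spirit of Brenier \cite{Br}. The wave in 3) is aimed by exchanging the roles of space and time, a device from control theory \cite{Ci}.

Two limitations should be stated. The singularity we obtain is a splash; we do not prove that the curvature can blow up. Also, the data are small in $C^l$ but are spread over a long interval, so they need not be small in energy.

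Section \ref{S:heur} explains the limit formally. Section \ref{S:geo} contains the geometric identities and the expansion in $h$. The theorems are stated and proved in Section \ref{S:main}. Their proofs use an example constructed in Section \ref{S:ex} and the product and elliptic estimates of Section \ref{S:app}.

\subsection*{Notations}
We write $\D_t=\p_t+\nabla_v$, and $\omega$ is the vorticity. On $\p\Omega_t$, $N$ is the outward normal, $\Pi=\nabla^\top N$, $\kappa=\operatorname{tr}\Pi$, and $\LB$ is the Laplace--Beltrami operator. The harmonic extension of $f$ is $f_\CH$, and $\CN f=\nabla_Nf_\CH$. The operator $\Delta^{-1}$ has zero Dirichlet data. Thus
\[
p=p_{v,v}+\ep^2\kappa_\CH,\qquad p_{v,v}=-\Delta^{-1}\operatorname{tr}(Dv)^2 .
\]
Constants implicit in $\les$ and $O(\cdot)$ do not depend on $h$.

\section{The geometry behind the limit}\label{S:heur}

This section is formal and is not used in the proofs.

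\subsection{Lagrangian formulation}
Solutions of (E, BC) are critical points of the action
\[
\int\Big(\int_{\Omega_0}\tfrac12|u_t|^2\,dy-\ep^2\operatorname{Area}(\p\Omega_t)\Big)dt
\]
among volume preserving maps $u$. A sheet of initial thickness $2h\rho_0$ has two faces, and it can preserve its volume by adjusting its thickness. For $\ep^2=h$ the action is therefore, to leading order,
\[
2h\int\Big(\int_\Sigma\tfrac12\rho_0|Y_t|^2\,dS_0-\operatorname{Area}(Y)\Big)dt ,
\]
with no constraint on $Y$. Its Euler--Lagrange equation is (M).

\subsection{Linearization}
For a normal displacement $\xi$ of the boundary, the main part of the linearized potential energy is
\[
\int_{\p\Omega_t}h|\nabla^\top\xi|^2-\nabla_Np\,|\xi|^2\,dS .
\]
The pressure on the two faces is close to $\pm hH$, so $-\nabla_Np$ is close to $\mp H/\rho$. If the unfavorable face bounded a deep fluid, waves of length $h^{1/2}$ would grow at the rate $h^{-1/4}$.

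These waves are much longer than the thickness, however, so both faces take part in them. The second term in the energy is the integral of
\[
-\frac H\rho(\xi_+-\xi_-)(\xi_++\xi_-).
\]
The last factor is the change of thickness, which is $h$ times a tangential divergence. After an integration by parts, this term is controlled by the capillary energy and the $L^2$ norm of the displacement.

\section{The geometry of evolving sheets}\label{S:geo}

\subsection{Material derivatives}
We use the following identities from \cite[Sections 3 and 4]{SZ1}:
\begin{align}
\D_tN&=-((Dv)^*N)^\top,\qquad \D_t\omega=-(Dv)^*\omega-\omega Dv,\label{E:dtN}\\
[\D_t,\nabla^\top]f&=-((Dv)^*\nabla^\top f)^\top+(\nabla_{\nabla^\top f}v\cdot N)N,\label{E:dtgrad}\\
\D_t\kappa&=-N\cdot\LB v-2\Pi\cdot D^\top v,\label{E:dtk}\\
[\D_t,\CN]f&=\nabla_N\Delta^{-1}\nabla\cdot\big((Dv+(Dv)^*)\nabla f_\CH\big)
-\nabla f_\CH\cdot\nabla_Nv-\nabla_{\nabla^\top f}v\cdot N.\label{E:dtDN}
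\end{align}

\noindent{\bf Computing $\D_t^2\kappa$.}
Since $\LB N=\nabla^\top\kappa-|\Pi|^2N$, the right side of \eqref{E:dtk} equals
\[
-\LB(v\cdot N)-|\Pi|^2v\cdot N+v\cdot\nabla^\top\kappa
\]
for any vector field $v$. Apply $\D_t$ to \eqref{E:dtk}, and use this form for the terms containing $\D_tv=-\nabla p$. We obtain
\begin{equation}\label{E:dttk}
\D_t^2\kappa=\LB\nabla_Np+|\Pi|^2\nabla_Np-\nabla^\top p\cdot\nabla^\top\kappa+R .
\end{equation}
By \eqref{E:dtN} and \eqref{E:dtgrad}, $R$ is a sum of products of the types $\nabla v\,\nabla^2v$ and $\Pi\,\nabla v\,\nabla v$, with coefficients polynomial in $N$.

\subsection{Expansion in the thickness}
Let $\Sigma$ be a closed connected manifold of dimension $n-1$, and let $\rho_0>0$ be smooth. Let $Y$ be a smooth solution of (M) on $[0,T]\times\Sigma$, consisting of two-sided immersions, with $Y(0)$ an embedding. We take $\ep^2=h$.

\smallskip
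\noindent{\bf The initial data.}
The domain $\Omega_0$ is the image of $\CM=\Sigma\times[-1,1]$ under
\begin{equation}\label{E:u0}
u(0,\alpha,z)=Y(0,\alpha)+hz\rho_0(\alpha)\nu(0,\alpha).
\end{equation}
The volume element is $h\,m\,dS_0\,dz$, where $m=\rho_0+O(h)$ is a polynomial in $hz$. Write points of $\Omega_0$ as $Y(0,\alpha)+s\nu(0,\alpha)$. Let $V$ be the vector field dual to the one-form
\[
Y_t(0,\alpha)\cdot d_\alpha Y(0,\alpha)+d\big(s\,(Y_t\cdot\nu)(0,\alpha)\big),
\]
and set
\begin{equation}\label{E:v0}
v_0=V-\nabla\Delta^{-1}\nabla\cdot V .
\end{equation}
This field is divergence free. It is curl free if $Y_t\cdot d_\alpha Y$ is closed at $t=0$, which is automatic for $n=2$.

In the variables $(\alpha,z)$ we have $h^2\Delta=\rho_0^{-2}\p_z^2+O(h)$. Hence $\Delta^{-1}\nabla\cdot V$ can be expanded in powers of $h$, starting with $h^2$, with coefficients polynomial in $z$. The maximum principle and elliptic regularity justify the expansion in every $C^l(\CM)$. So $v_0\circ u(0)$ also has such an expansion, with leading term $Y_t(0)$.

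\begin{lemma}\label{L:app}
There are smooth functions $u_j(t,\alpha,z)$, with $u_0=Y$ and $\nu\cdot\p_zu_1=\rho$, with the following property. For each $K\ge3$ and small $h$ there are immersions $u^a(t)$ of $\Sigma\times[-\frac32,\frac32]$ and functions $p^a$, smooth in $(t,\alpha,z,h)$ up to $h=0$, such that
\[
u^a=\sum_{j\le K}h^ju_j+O(h^{K+1}),\qquad p^a=hHz+O(h^2),\qquad (u^a)^*dx=h\,m\,dS_0\,dz .
\]
The velocity $v^a=u^a_t$ is divergence free, $\nabla v^a$ is smooth in $(t,\alpha,z,h)$ up to $h=0$, and
\begin{equation}\label{E:res}
\p_tv^a+\nabla_{v^a}v^a+\nabla p^a=O(h^K),\qquad (p^a-h\kappa^a)|_{z=\pm1}=O(h^K).
\end{equation}
At $t=0$, $u^a$ is given by \eqref{E:u0} and $v^a-v_0=O(h^K)$. These bounds hold for all derivatives in $(t,\alpha,z)$.
\end{lemma}

\begin{proof}
We look for formal series $u=\sum_{j\ge0}h^ju_j$ and $P=\sum_{j\ge1}h^jP_j$, with coefficients polynomial in $z$, which solve
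\begin{gather}
u^*dx=h\,m\,dS_0\,dz,\qquad u_{tt}\cdot\p_zu+\p_zP=0,\qquad P|_{z=1}=h\kappa_+,\label{E:A}\\
u_{tt}\cdot d_\alpha u+d_\alpha P=0,\label{E:B}\\
P|_{z=-1}=h\kappa_- .\label{E:C}
\end{gather}
Here $\kappa_\pm=\pm H+O(h)$ are the mean curvatures of the faces.

Given $u_0,\dots,u_{j-1}$, the terms of order $h^j$ in \eqref{E:A} determine first $\nu\cdot\p_zu_j$ and then $P_j$. The tangential part of $\p_zu_j$ is not needed for this, because $Y_{tt}$ is normal. For $j=1$ we get $\nu\cdot\p_zu_1=\rho$ and $P_1=Hz$.

Assume that \eqref{E:B} holds through order $h^{j-1}$ and \eqref{E:C} through order $h^j$. This is true for $j=1$. Write $u_j=a(t,\alpha)+c(t,\alpha,z)$, where $c$ has mean zero over $|z|\le1$. Then $\nu\cdot c$ is already known. At order $h^j$, \eqref{E:B} reads
\[
\p_t^2u_j\cdot d_\alpha Y-\frac H\rho\,\nu\cdot d_\alpha u_j=\text{known terms}.
\]
We have $\nu\cdot d_\alpha c=d_\alpha(\nu\cdot c)-c\cdot d_\alpha\nu$. So the mean zero part of this equation is a linear ODE in $t$ for the tangential part of $c$, and we solve it.

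It remains to find $a$. Let a dot denote the variation of a geometric quantity when $Y$ is varied in the direction $a$, and let
\[
\CL a=a_{tt}+(H\nu/\rho)^{\textstyle\cdot}
\]
be the linearization of (M). Since $\dot\nu\cdot d_\alpha Y=-\nu\cdot d_\alpha a$, the mean of \eqref{E:B} prescribes $\CL a\cdot d_\alpha Y$.

Next, by \eqref{E:A}, equation \eqref{E:C} is equivalent to
\[
h(\kappa_+-\kappa_-)+\int_{-1}^1u_{tt}\cdot\p_zu\,dz=0 .
\]
The first equation of \eqref{E:A} gives $\nu\cdot\p_zu_{j+1}=\dot\rho-\dot\nu\cdot\p_zu_1$ up to known terms. Let $\tau$ be the tangential part of $\int_{-1}^1\p_zu_1\,dz$. The terms of order $h^{j+1}$ in the last display which contain $a$ are then
\[
2\dot H+(2\rho\nu+\tau)\cdot a_{tt}-\frac H\rho(2\dot\rho-\dot\nu\cdot\tau)=(2\rho\nu+\tau)\cdot\CL a .
\]
Thus the two remaining conditions amount to $\CL a=F$, with $F$ known and smooth.

This linear equation has a smooth solution on $[0,T]$ for any smooth Cauchy data; compare \cite{No}. Indeed, for $a=\xi\nu+a^\top$,
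\[
\rho\,\CL a=\rho a_{tt}+(-\Delta\xi+H\operatorname{div}a^\top)\nu-H\nabla\xi+\text{terms of order zero in }a .
\]
For large $C$ the energy
\[
\int_\Sigma\rho|a_t|^2+|\nabla\xi|^2-2Ha^\top\cdot\nabla\xi+C|a|^2\;dS_t
\]
is positive definite and satisfies a Gronwall inequality. The same is true after the equations for $\xi$ and $a^\top$ are differentiated $l$ times in $\alpha$. This is because the commutators contain at most $l+1$ derivatives of $\xi$ and $l$ derivatives of $a^\top$ and $a_t$. Existence follows by the usual regularization.

We take the Cauchy data for $a$ and for the tangential part of $c$ from the expansions of \eqref{E:u0} and \eqref{E:v0}. The data for $\nu\cdot c$ then agree as well. Indeed, the exact initial data satisfy the first equation of \eqref{E:A} and, since $\nabla\cdot v_0=0$, its time derivative. This completes the induction.

Truncate both series at order $h^K$. The truncated map has volume element $h\,\tilde m\,dS_0\,dz$ with $\tilde m=m+O(h^K)$. Define $\tilde z=z+O(h^K)$ by $\int_0^{\tilde z}\tilde m=\int_0^zm$, and let $u^a$ be the truncated map evaluated at $\tilde z$. It has exactly the required volume element, so $\nabla\cdot v^a=0$. Eulerian derivatives are combinations of $\p_\alpha$ and $h^{-1}\p_z$ with smooth coefficients. This gives \eqref{E:res}. Since $\p_zv^a=O(h)$, it also gives the claim on $\nabla v^a$.
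\end{proof}

\section{Main Results}\label{S:main}

Let $u(t,\alpha,z)$ be the position at time $t$ of the particle which starts at the point \eqref{E:u0}. We say that the solution has a \emph{splash} at time $T_*$ if $u$ is smooth on $[0,T_*]\times\CM$, $u(t)$ is an embedding for $t<T_*$, and $u(T_*)$ is an immersion which is not injective. Since $u(T_*)$ is a limit of embeddings, it can identify only boundary points.

We use the local theory in the following form \cite{CS1,SZ2}, which is the same in the periodic setting. Smooth data generate a unique smooth solution. It can be continued as long as the boundary stays embedded and the Sobolev norms of $v$ and $\p\Omega_t$ stay bounded.

\smallskip
\noindent{\bf Statements of the theorems.}

\begin{theorem}\label{T:limit}
Let $Y$ be a solution of (M) on $[0,T]$ as in Section \ref{S:geo}, and let $\ep^2=h$. For all small $h$, the solution of (E, BC) with data \eqref{E:u0}, \eqref{E:v0} is smooth up to a time $T_h\le T$, and either $T_h=T$ or there is a splash at $T_h$. For every $l$, and $h$ small depending on $l$,
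\begin{equation}\label{E:conv}
\sup_{t\le T_h}\ \sum_{i=0}^1\Big|\p_t^i\Big(u-\sum_{j\le l}h^ju_j\Big)\Big|_{C^l(\CM)}\le C_l\,h^{l+1}.
\end{equation}
If every $Y(t)$ is an embedding, there is no splash. If $Y(T)$ has a transversal self-intersection, there is a splash.
\end{theorem}

\begin{theorem}\label{T:splash}
Let $n\ge2$, $\ep=1$, $l\ge0$ and $\delta>0$. There exist $L>0$ and a smooth, divergence free and curl free velocity on
\[
\Omega_0=(\RR/L\ZZ)^{n-1}\times(-1,1)
\]
for which the solution of (E, BC) has a splash at a finite time $T_*$, and
\[
|v(t)|_{C^l(\Omega_t)}+|\Pi(t)|_{C^l(\p\Omega_t)}\le\delta,\qquad 0\le t<T_* .
\]
\end{theorem}

\noindent{\bf The two estimates.}
Fix integers $k\ge n+5$ and $K\ge4$, and take $u^a$ from Lemma \ref{L:app}. We use the immersion $u^a(t)$ as a coordinate system and describe the fluid by
\begin{equation}\label{E:graph}
\Omega_t=\{-1-\zeta_-(t,\alpha)<z<1+\zeta_+(t,\alpha)\},\qquad w=v-v^a .
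\end{equation}
Initially $\zeta=(\zeta_+,\zeta_-)=0$ and $w=O(h^K)$.

\begin{proposition}\label{P:low}
As long as $t\le T$, \eqref{E:graph} holds and $|\zeta|_{C^1(\Sigma)}\les h^2$, we have
\[
|w|_{L^2(\Omega_t)}+h^{3/2}|\zeta|_{H^1(\Sigma)}\les h^{K-1}.
\]
\end{proposition}

For the higher norms we pass to the rescaled variables $x/h$ and $t/h$. This leaves $v$ and $p$ unchanged and replaces $\ep$ by $1$. Let $g_0$ be the metric induced by $Y(0)$, and give $\CM$ the metric $h^{-2}g_0+dz^2$. This metric has bounded geometry, uniformly in $h$, and volume $O(h^{1-n})$.

Let $\tilde\zeta$ be the harmonic function for this metric with boundary values $\pm\zeta_\pm$. Parametrize the rescaled fluid domain by
\[
\Phi(\alpha,z)=h^{-1}u^a(\alpha,z+\tilde\zeta),\qquad(\alpha,z)\in\CM .
\]
We identify functions with their compositions with $\Phi$, and the norms below refer to the rescaled metric. Set
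\[
\sS=h^{(1-n)/2}+|\zeta|_{H^{3k+1}(\p\CM)}+|v|_{H^{3k}(\CM)} .
\]

\begin{proposition}\label{P:high}
As long as the rescaled time is at most $T/h$ and
\begin{equation}\tag{H}
|\zeta|_{C^{2k+2}(\p\CM)}+|w|_{C^{2k+2}(\CM)}\le h^3,
\end{equation}
we have $\sS\les h^{(1-n)/2}$.
\end{proposition}

\noindent{\bf Proof of Proposition \ref{P:low}.}
We work in the original variables.

\smallskip
\noindent{\it Step 1. The energy identity.}
Let
\[
q_\pm=\int_0^{\zeta_\pm}m(\alpha,\pm(1+s))\,ds=\rho_0\zeta_\pm+O(h|\zeta_\pm|).
\]
The coordinates $(\alpha,z)$ move with $v^a$, and their volume element does not depend on $t$. The kinematic condition on the two faces is therefore
\begin{equation}\label{E:kin}
w\cdot N\,dS=h\,\p_tq_\pm\,dS_0 .
\end{equation}
Let $\CW(t,\zeta)$ be the value of
\[
h\operatorname{Area}(\p\Omega)-\int_\Omega p^a\,dx
\]
on the domain \eqref{E:graph}, minus its value for $\zeta=0$. Write $\p_t\CW$ for the derivative at fixed $\zeta$. The first variation formula gives
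\[
\frac d{dt}\CW=\p_t\CW+\int_{\p\Omega_t}(h\kappa-p^a)\,w\cdot N\,dS .
\]
By \eqref{E:res}, $\D_tw+\nabla_wv^a+\nabla(p-p^a)=O(h^K)$. Multiply by $w$ and integrate. Since $p=h\kappa$ on the boundary, the boundary terms cancel, and
\begin{equation}\label{E:rel}
\frac d{dt}\Big(\tfrac12|w|_{L^2}^2+\CW\Big)\le\p_t\CW+C|w|_{L^2}^2+Ch^{2K}.
\end{equation}

\noindent{\it Step 2. Taylor expansion of $\CW$.}
The functional $\CW$ is $h^2$ times the integral of a smooth function of $(t,\alpha,h,\zeta,\nabla\zeta)$. Its cubic Taylor remainder in $\zeta$ is therefore
\[
O(h^2|\zeta|_{C^1}|\zeta|_{H^1}^2)=O(h^4|\zeta|_{H^1}^2).
\]
Its variational derivative with respect to $\zeta_\pm$ is $hm(h\kappa-p^a)$, evaluated on the corresponding face. By \eqref{E:res}, the linear part of $\CW$ is $O(h^{K+1}|\zeta|_{L^2})$.

To find the quadratic part we linearize the variational derivative at $\zeta=0$. The linearization of $\kappa$ is $h$ times a second order operator. Its coefficients are smooth up to $h=0$, where its principal part is $-\rho\Delta$. The linearization of $p^a$ is $\pm(hH+O(h^2))\zeta_\pm$. After an integration by parts, the quadratic part is $\frac12B$ with
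\begin{equation}\label{E:quad}
B=h^3\sum_\pm\int_\Sigma G_\pm(\nabla\zeta_\pm,\nabla\zeta_\pm)+b_\pm\zeta_\pm^2\;dS_0
-h^2\int_\Sigma\rho_0H(\zeta_+^2-\zeta_-^2)\,dS_0 .
\end{equation}
Here $G_\pm$ and $b_\pm$ are smooth in $(t,\alpha,h)$, and $G_\pm$ is uniformly positive definite. The expansion of $\p_t\CW$ has the same form, with the coefficients differentiated in $t$.

\smallskip
\noindent{\it Step 3. Cancellation between the faces.}
For a function $\phi(\alpha)$ we have $|\nabla\phi|_{L^2(\Omega_t)}\les h^{1/2}|\phi|_{H^1(\Sigma)}$. If $\phi$ is multiplied by a cutoff in $z$, the factor $h^{1/2}$ becomes $h^{-1/2}$. Insert these functions in
\[
\int_{\p\Omega_t}\phi\,w\cdot N\,dS=\int_{\Omega_t}\nabla\phi\cdot w\,dx ,
\]
use \eqref{E:kin}, and integrate in time. With $I(t)=\int_0^t|w|_{L^2}\,dt'$, this gives
\[
|q_++q_-|_{H^{-1}}\les h^{-1/2}I,\qquad |q_\pm|_{H^{-1}}\les h^{-3/2}I .
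\]
Put $X=h^{3/2}|\zeta|_{H^1}$. The second bound gives
\[
h^3|\zeta|_{L^2}^2\les h^3\sum_\pm\int q_\pm\zeta_\pm\,dS_0\les IX .
\]
The first bound gives, for $\beta=H$ or $\beta=H_t$,
\[
h^2\Big|\int\rho_0\beta(\zeta_+^2-\zeta_-^2)\,dS_0\Big|
\les h^2|q_++q_-|_{H^{-1}}|\zeta|_{H^1}+h^3|\zeta|_{L^2}^2\les IX .
\]
Together with Step 2, these bounds show that
\[
\CW\ge cX^2-CI^2-Ch^{2K-2},\qquad|\p_t\CW|\les X^2+I^2+h^{2K-2}.
\]
Since $I^2\le T\int_0^t|w|_{L^2}^2\,dt'$, the proposition follows from \eqref{E:rel} and Gronwall's inequality. \hfill$\square$

\medskip
\noindent{\bf Proof of Proposition \ref{P:high}.}
We work in the rescaled variables. Let $|f|_\sigma$ denote the $H^\sigma(\CM)$ norm of a function on $\CM$, or the $H^{\sigma-1/2}(\p\CM)$ norm of a function on $\p\CM$. The index $\sigma$ is a multiple of $\frac12$. It is at least $0$ in the first case and at least $1$ in the second.

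Put $d=k+\frac14$. We write $f\in\CB^\sigma$ if
\[
|f|_\sigma\les\sS,\qquad\text{and}\qquad |f|_{C^{\sigma-d}}\les1\ \text{ in case }\sigma>d .
\]
We write $f\in\CB_h^\sigma$ if in addition this H\"older norm, when it is present, is $O(h)$. The notation $f\in h\CB^\sigma$ means $h^{-1}f\in\CB^\sigma$. By Lemma \ref{L:app}, (H) and Moser's inequality,
\begin{equation}\label{E:base}
D\Phi,\ (D\Phi)^{-1},\ N\in\CB^{3k+\frac12},\qquad
\Pi\in\CB_h^{3k-\frac12},\qquad\nabla v\in\CB_h^{3k-1}.
\end{equation}
The rules for computing with these classes are Lemmas \ref{L:prod} and \ref{L:ell}. They show that $\D_t\kappa\in\CB_h^{3k-2}$. They also show that $A=-\LB\CN$ lowers the index by $3$ in each class, when $4\le\sigma\le3k$.

Following \cite{SZ1}, we define
\begin{gather*}
f=A^{k-1}\kappa\in\CB_h^{5/2},\qquad g=A^{k-1}\D_t\kappa\in\CB_h^{1},\\
E=\int_{\p\Omega_t}g\,\CN g+|\nabla^\top\CN f|^2\,dS+|\omega|_{H^{3k-1}(\Omega_t)}^2\les\sS^2 .
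\end{gather*}

\noindent{\it Step 1. The equation for $\kappa$.}
We have $\operatorname{tr}(Dv)^2\in h\CB^{3k-1}$, and hence $\nabla p_{v,v}\in h\CB^{3k}$. Each of the last three terms of \eqref{E:dttk} contains two factors from the classes $\CB_h$. Therefore
\begin{equation}\label{E:wave}
\D_t^2\kappa+A\kappa\in h\CB^{3k-2}.
\end{equation}

\noindent{\it Step 2. Commutators.}
Let $\phi\in\CB_h^\sigma$ be a function on the boundary, with $\frac52\le\sigma\le3k-\frac12$. Then $\nabla v\,\nabla\phi_\CH\in h\CB^{\sigma-1}$, so \eqref{E:dtDN} gives
\[
[\D_t,\CN]\phi\in h\CB^{\sigma-1}.
\]
If $\sigma\ge4$, we apply \eqref{E:dtgrad} to both derivatives in $\LB=\nabla^\top\cdot\nabla^\top$ and get
\[
[\D_t,A]\phi\in h\CB^{\sigma-3}.
\]
We use this for $\phi=A^j\kappa$ and $\phi=A^j\D_t\kappa$, $j\le k-2$. Together with \eqref{E:wave}, it yields
\begin{equation}\label{E:sys}
\D_t\CN f-\CN g\in h\CB^{3/2},\qquad\D_tg+Af\in h\CB^{1}.
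\end{equation}

\noindent{\it Step 3. Evolution of $E$.}
Recall that $|\nabla v|_{L^\infty}\les h$ and $\int g\,\CN g\,dS=\int|\nabla g_\CH|^2dx$. By \eqref{E:dtgrad} and \eqref{E:sys},
\begin{align*}
\frac d{dt}\int g\,\CN g\,dS&=2\int\CN g\,\D_tg\,dS+O(h\sS^2)
=-2\int\CN g\,Af\,dS+O(h\sS^2),\\
\frac d{dt}\int|\nabla^\top\CN f|^2dS&=2\int\nabla^\top\CN f\cdot\nabla^\top\CN g\,dS+O(h\sS^2).
\end{align*}
The two main terms cancel.

Now differentiate the vorticity equation in \eqref{E:dtN} up to $3k-1$ times. Each resulting error is a product of two derivatives of $\nabla v$, of total order at most $3k-1$. The factor of lower order is $O(h)$ in $L^\infty$ by \eqref{E:base}. We conclude that
\begin{equation}\label{E:dE}
\Big|\frac{dE}{dt}\Big|\les h\sS^2 .
\end{equation}

\noindent{\it Step 4. $E$ controls $\sS$.}
Write $o(\sS)$ for a quantity which is bounded by $\theta\sS+C_\theta h^{(1-n)/2}$ for every $\theta>0$. By interpolation, $|D\Phi|_{3k-1}=o(\sS)$. So the last terms in \eqref{E:ell} and \eqref{E:divcurl} are $o(\sS)$ in all the applications below.

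We also have
\[
|A\phi|_{L^2}\les|\phi|_{7/2}\le\theta|\phi|_4+C_\theta|\phi|_{L^2}.
\]
The functions $\kappa$ and $\D_t\kappa$ are bounded. By induction, $A^j\kappa$ and $A^j\D_t\kappa$ therefore have $L^2$ norm $o(\sS)$ for $j\le k-1$. It follows that
\[
|g|_1+|\CN f|_{3/2}\les E^{1/2}+o(\sS).
\]
Apply \eqref{E:ell} to $f_\CH$ with the operator $\nabla_N$. Then apply it $k-1$ times to each of the two chains with the operator $\LB\nabla_N$. We obtain
\[
|\kappa|_{3k-\frac12}+|\D_t\kappa|_{3k-2}\les E^{1/2}+o(\sS).
\]
By \eqref{E:mc}, the same bound holds for $|\zeta|_{H^{3k+1}}$.

In \eqref{E:dtk}, the term $\Pi\cdot D^\top v$ has $|\cdot|_{3k-2}$ norm $o(\sS)$ by interpolation. The chain rule gives $|\omega|_{3k-1}\les E^{1/2}+o(\sS)$. Indeed, a term with more than $2k$ derivatives on one factor $\Phi$ has all its other factors bounded. Now \eqref{E:divcurl} bounds $|v|_{3k}$, and we arrive at
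\[
\sS^2\les E+h^{1-n}.
\]
Initially $\sS^2\les h^{1-n}$. The proposition follows from \eqref{E:dE} and Gronwall's inequality on $[0,T/h]$. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{T:limit}.}
Consider the largest interval $[0,T_h)\subset[0,T)$ on which the solution is smooth and embedded, has the form \eqref{E:graph}, and satisfies (H). Condition (H) implies $|\zeta|_{C^1(\Sigma)}\les h^2$, so both propositions apply. In the rescaled norms they give
\[
|\zeta|_{L^2}+|w|_{L^2}\les h^{K-n-2},\qquad|\zeta|_{H^{3k}}+|w|_{H^{3k}}\les h^{(1-n)/2}.
\]
The second exponent does not depend on $K$. Since $3k>2k+2+\frac n2$, interpolation and Sobolev's inequality yield
\begin{equation}\label{E:close}
|\zeta|_{C^{2k+2}}+|w|_{C^{2k+2}}\les h^{K'},
\end{equation}
where $K'\to\infty$ as $K\to\infty$. Choose $K$ so that $K'\ge4$. For small $h$ this strictly improves (H).

All higher Sobolev norms are also bounded on $[0,T_h)$, with constants depending on $h$. To see this, note that the bound on $\sS$ controls $\zeta$ and $v$ in $C^{2k+4}$. The proof of Proposition \ref{P:high} then applies with $k+1$ in place of $k$ and with constants in place of the factors $h$; Step 4 uses only interpolation. We continue by induction.

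Hence $u$ extends smoothly to $t=T_h$, and it is an immersion there because it preserves volume. If $u(T_h)$ is injective and $T_h<T$, the local theory and \eqref{E:close} contradict the maximality of $T_h$. This proves the first assertion.

In the coordinates $(\alpha,z)$ the particles move with velocity $(Du^a)^{-1}w$. Taking $k$ and then $K$ large, we obtain \eqref{E:conv} from \eqref{E:close}.

Suppose that every $Y(t)$ is an embedding. Use tubular coordinates around $Y(t)$, with the normal coordinate divided by $h$. In these coordinates $u^a(t)$ is $C^1$-close to the embedding $(\alpha,z)\mapsto(\alpha,\nu\cdot u_1)$. So $u^a(t)$ is injective, and there is no splash.

Suppose instead that $Y(T)$ has a transversal self-intersection. If there were no splash, $u(T,\cdot,0)$ would be an injective map $C^1$-close to $Y(T)$. This is impossible. \hfill$\square$

\medskip
\noindent{\bf Proof of Theorem \ref{T:splash}.}
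It suffices to treat $n=2$, since the solution can be taken independent of the other variables. Apply Theorem \ref{T:limit} to the membrane of Proposition \ref{P:ex} below. The initial domain is the flat strip $|x_2|<h$, the velocity is curl free, and there is a splash for all small $h$.

In the rescaled variables the strip is $|x_2|<1$ and $\ep=1$. By Lemma \ref{L:app} and \eqref{E:close}, with $k$ large, we have $|v|\le C\delta+O(h)$. The $C^l$ norms of $\nabla v$ and $\Pi$ are $O(h)$. We first decrease $\delta$ by an absolute factor and then take $h$ small. \hfill$\square$

\section{An example of a flat membrane which crosses itself}\label{S:ex}

We identify $\RR^2$ with $\mathbb C$. If $\rho_0=1$ and $Y(0,\alpha)=\alpha$, then (M) becomes
\begin{equation}\label{E:string}
Y_{tt}=\big(Y_\alpha/|Y_\alpha|\big)_\alpha .
\end{equation}

\begin{proposition}\label{P:ex}
For every small $\delta>0$ there is a smooth immersed solution of \eqref{E:string} on some interval $[0,T]$ with the following properties. The function $Y-\alpha$ is periodic in $\alpha$, $Y(0,\alpha)=\alpha$, and $|Y_t|\le C\delta$ with $C$ absolute. The curve $Y(T)$ has a transversal self-intersection.
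\end{proposition}

\subsection{The compression and the loop}
Fix an odd $\chi\in C_c^\infty(-5,5)$ such that $b=1-\chi_\alpha$ vanishes on $[-2,2]$ and is positive elsewhere. We require that $b=\exp(-1/(|\alpha|-2))$ when $|\alpha|-2$ is small and positive. Put
\[
\lambda=1-\delta t,\qquad e_0=1-\delta t\chi_\alpha=\lambda+(1-\lambda)b .
\]
Then $\alpha-\delta t\chi$ solves \eqref{E:string} while $\lambda>0$, and its derivative in $\alpha$ is $e_0$. Near $|\alpha|=2$ we have $|\p_\alpha^jb|\le C_jb|\log b|^{2j}$. Hence
\begin{equation}\label{E:log}
|\p_\alpha^je_0|\le C_j|\log\lambda|^{2j}e_0,\qquad0<\lambda\le\tfrac12 .
\end{equation}

Next we fix a smooth function $\gamma=\gamma_1+i\gamma_2$. Let $\gamma_2$ be even and supported in $|\alpha|\le\frac34$, with $\p_\alpha\gamma_2\ne0$ for $0<|\alpha|<\frac34$. Let $\gamma_1$ be odd and supported in $\frac14\le|\alpha|\le\frac12$, and such that $\alpha+\gamma_1$ has a simple zero at $\frac38$. Then:
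\begin{enumerate}
\item[(a)] $|r+\gamma_\alpha|\ge cr$ for all real $r\ge1$;
\item[(b)] the curve $\alpha+\gamma(\alpha)$ crosses itself transversally at $\alpha=\pm\frac38$.
\end{enumerate}
Both properties persist under $C^1$-small changes of $\gamma$.

\subsection{Aiming a linear wave}
Let $\lambda_1=c_0\delta^2$ with $c_0$ a small absolute constant, and let $t_1$ be the time at which $\lambda=\lambda_1$. Small transverse perturbations of the compression satisfy
\begin{equation}\label{E:lin}
y_{tt}=(y_\alpha/e_0)_\alpha .
\end{equation}
We construct a smooth solution on $[0,1/\delta)\times\RR$, supported in a bounded set, such that
\begin{equation}\label{E:aim}
y(0,\cdot)=0,\qquad(y,y_t)(t_1,\alpha)=(\gamma_2(\alpha),0)\ \text{ for }|\alpha|\le4 .
\end{equation}

For the moment, modify $e_0$ outside $0\le t\le t_1$ so that it is smooth and positive for all $t$. We keep it bounded by an absolute constant and equal to $1$ for $|\alpha|\ge5$. Let $y^1$ be the solution of \eqref{E:lin} with data $(\gamma_2,0)$ at $t_1$. Multiply its Cauchy data on the line $\alpha=0$ by a cutoff which equals $0$ for $t\le t_1/3$ and $1$ for $t\ge2t_1/3$.

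With these data, solve \eqref{E:lin} on $|\alpha|\le6$ using $\alpha$ as the evolution variable. The speed $|dt/d\alpha|=\sqrt{e_0}$ is bounded independently of $\delta$, while $t_1$ is of order $1/\delta$. So the solution $y$ agrees with $y^1$ near $t=t_1$ and vanishes for $t\le t_1/4$.

For $5\le\alpha\le6$ we can write $y=F(t+\alpha)+G(t-\alpha)$, where $F$ and $G$ vanish on $(-\infty,6]$. Cut off $F$ beyond $t_1+6$, and define
\[
y=F(t+\alpha)-F(\alpha-t)+G(t-\alpha),\qquad\alpha\ge5,\quad0\le t\le t_1 .
\]
This extends $y$, has bounded support, and vanishes at $t=0$. Do the same for $\alpha\le-5$. Then continue past $t_1$ with the original $e_0$. This proves \eqref{E:aim}. From now on we regard all functions as periodic, with a period larger than their supports.

After time $t_1$, signals travel a distance at most
\[
\int_0^{\lambda_1}\frac{d\lambda}{\delta\sqrt\lambda}=2\sqrt{c_0}\le\frac12 .
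\]
Thus $y=0$ for $\frac32\le|\alpha|\le\frac72$. For $|\alpha|\ge3$ the coefficient $e_0$ is bounded below, so $y$ is smooth there up to $\lambda=0$.

For $|\alpha|\le2$ the equation is $\delta^2\lambda y_{\lambda\lambda}=y_{\alpha\alpha}$. The energy $\int\delta^2\lambda y_\lambda^2+y_\alpha^2\,d\alpha$ decreases as $\lambda$ decreases. The same holds for all derivatives of $y$ in $\alpha$. Hence $|y_{\lambda\lambda}|_{C^j}\le C_j/(\delta^2\lambda)$, and
\begin{equation}\label{E:freeze}
|y-\gamma_2|_{C^j[-2,2]}+|\lambda y_\lambda|_{C^j[-2,2]}\le C_jc_0,\qquad0<\lambda\le\lambda_1 .
\end{equation}

\subsection{The nonlinear solution}
We now fix $c_0$ and $\delta$, and let constants depend on them. For small $\mu>0$ put
\[
Y^a=\alpha-\delta t\chi+\mu(\delta t\gamma_1+iy).
\]
Let $Y$ be the solution of \eqref{E:string} with the same Cauchy data at $t=0$. We follow it up to the time $T$ at which $\lambda=\mu$.

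Write $Z=Y_\alpha=|Z|e^{i\theta}$ and $Z^a=Y^a_\alpha$. The equation $Z_{tt}=(Z/|Z|)_{\alpha\alpha}$ is equivalent to
\begin{equation}\label{E:logZ}
(\log Z)_{tt}+(\log Z)_t^2=|Z|^{-1}(i\theta_{\alpha\alpha}-\theta_\alpha^2).
\end{equation}
This is a symmetrizable hyperbolic system for $(|Z|,|Z|_t,\theta_t,\theta_\alpha)$. Its solution stays smooth as long as these unknowns are bounded in $H^2$ and $|Z|$ is bounded below. By \eqref{E:lin}, $Z^a$ solves the equation on $[0,t_1]$ up to an error $O(\mu^2)$. So on this interval $Z-Z^a=O(\mu^2)$, with all derivatives.

For $\mu\le\lambda\le\lambda_1$ write $Z^a=e_0(1+\vartheta)$. Then $\vartheta$ vanishes for $\frac32\le|\alpha|\le\frac72$. By (a) and \eqref{E:freeze},
\begin{equation}\label{E:vt}
|1+\vartheta|\ge c,\qquad|\p_\alpha^j\vartheta|+|\lambda\p_\alpha^j\vartheta_\lambda|\le C_j\mu/\lambda .
\end{equation}
We have $Z^a_{tt}=i(\operatorname{Im}\vartheta)_{\alpha\alpha}$ and $Z^a/|Z^a|=1+i\operatorname{Im}\vartheta+O(|\vartheta|^2)$. Hence $Z^a$ solves the equation up to an error $O(\mu^2/\lambda^2)$, with all derivatives in $\alpha$.

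Use $\log(\lambda_1/\lambda)$ as the time variable, and denote derivatives in it by a prime. Put
\[
\psi=\log(Z/Z^a),\qquad\varphi=\operatorname{Im}\psi,\qquad
s^2=\frac{\lambda^2}{\delta^2|Z|},\qquad Q=(\log Z^a)' .
\]
Let $s_a$ and $\theta^a$ be the values of $s$ and $\theta$ for $Z^a$. Subtracting the two versions of \eqref{E:logZ} gives
\begin{equation}\label{E:psi}
\begin{split}
\psi''+(1+2Q)\psi'-is^2\varphi_{\alpha\alpha}
={}&-(\psi')^2-s^2(2\theta^a_\alpha+\varphi_\alpha)\varphi_\alpha\\
&+(s^2-s_a^2)\big(i\theta^a_{\alpha\alpha}-(\theta^a_\alpha)^2\big)+O(\mu^2/\lambda).
\end{split}
\end{equation}
With $D=\lambda^{1/8}\p_\alpha$, define
\[
\mathcal G^2=\sum_{j=0}^2\int|D^j\psi'|^2+s^2|D^j\varphi_\alpha|^2+\tfrac1{16}|D^j\psi|^2\,d\alpha .
\]
Assume for the moment that $\mathcal G\le\lambda^{1/4}$. By Sobolev's inequality, $\psi$, $\psi'$, $D\psi$ and $D\psi'$ are then $O(\lambda^{3/16})$ in $L^\infty$. In particular $s\le C\lambda^{1/2}$.

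By \eqref{E:vt}, $Q=-\lambda(1-b)/e_0+O(\mu/\lambda)$. Also $s'/s=-1-\frac12\operatorname{Re}(Q+\psi')$. Using \eqref{E:log}, we find
\[
-\operatorname{Re}(1+2Q)\le1+\frac{C\mu}\lambda,\qquad
\frac{s'}s\le\frac{C\mu}\lambda+C\lambda^{1/16},\qquad
|DQ|+|D^2Q|\le C\lambda^{1/16}.
\]
Moreover $D\log s$ is bounded in $L^\infty$, and $D^2\log s$ is bounded in $L^\infty$ up to a term which is $O(\mathcal G)$ in $L^2$.

Apply $D^j$ to \eqref{E:psi}, multiply by the complex conjugate of $D^j\psi'$, and integrate the real part. We list the contributions to $\mathcal G'/\mathcal G$.
\begin{itemize}
\item The term $(1+2Q)\psi'$ contributes at most $1+C\mu/\lambda+C\lambda^{1/16}$.
\item The principal part of $is^2\varphi_{\alpha\alpha}$ combines with the derivative of $s^2|D^j\varphi_\alpha|^2$, leaving the factor $s'/s$. Its commutators contain an extra factor $s\lambda^{-1/8}=O(\lambda^{3/8})$.
\item The first three terms on the right side contribute $O(\lambda^{3/16})$.
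\item The derivative of $\frac1{16}|D^j\psi|^2$ contributes at most $\frac18$.
\item The weight in $D$ is decreasing, so its derivative has a favorable sign.
\end{itemize}
Therefore
\[
\mathcal G'\le\Big(\frac54+\frac{C\mu}\lambda+C\lambda^{1/16}\Big)\mathcal G+\frac{C\mu^2}\lambda .
\]
The integral of $\mu/\lambda+\lambda^{1/16}$ against $d\lambda/\lambda$ over $[\mu,\lambda_1]$ is bounded independently of $\mu$. Since $\mathcal G=O(\mu^2)$ at $\lambda=\lambda_1$, we get
\[
\mathcal G\le C\mu^2\lambda^{-5/4}\le C\mu^{1/2}\lambda^{1/4}.
\]
For small $\mu$ this improves the assumption. So $Y$ is a smooth immersion on $[0,T]$, and $|\psi|_{C^1}\le C\lambda^{-3/16}\mathcal G\le C\mu^{1/2}$.

At time $T$ and for $|\alpha|\le2$,
\[
\mu^{-1}Y_\alpha=e^\psi\big(1+(1-\mu)\p_\alpha\gamma_1+iy_\alpha\big).
\]
By \eqref{E:freeze}, a translate of $\mu^{-1}Y(T)$ is within $Cc_0+o(1)$ of $\alpha+\gamma$ in $C^1[-2,2]$, with $C$ absolute. By (b), it crosses itself transversally.

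Finally, $|Y_{tt}|=|\theta_\alpha|\le C\mu/\lambda+C\mu^{1/2}$, and the integral of this over $[0,T]$ tends to zero with $\mu$. Hence $Y_t=-\delta\chi+o(1)$. This proves Proposition \ref{P:ex}. \hfill$\square$

\section{Appendix: Basic estimates}\label{S:app}

We use the rescaled variables and the classes defined in the proof of Proposition \ref{P:high}, and we assume (H). In charts of unit size on $\CM$, the operators $\nabla$ and $\nabla^\top$ have the form $a\,\p$. Here $\p$ is a coordinate derivative and $a\in\CB^{3k+1/2}$ is a smooth function of $D\Phi$.

\subsection{Products}

\begin{lemma}\label{L:prod}
Let $f\in\CB^\sigma$ and $g\in\CB^{\sigma'}$, with $\sigma\ge\max(\sigma',3k-3)$. Then $fg\in\CB^{\sigma'}$. If one factor is in the corresponding class $\CB_h$, then $fg\in\CB_h^{\sigma'}$. If both are, then $fg\in h\CB^{\sigma'}$.

In each class, taking the trace preserves the index, while $\nabla$ and $\nabla^\top$ lower it by one.
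\end{lemma}

\begin{proof}
If $\sigma'>d$, both factors have H\"older bounds. We use the algebra property of H\"older spaces and Moser's inequality
\[
|fg|_{\sigma'}\les|f|_{L^\infty}|g|_{\sigma'}+|f|_{\sigma'}|g|_{L^\infty}.
\]
If $\sigma'\le d$, then $\sigma-d\ge2k-\frac{13}4>\sigma'$, and so $|fg|_{\sigma'}\les|f|_{C^{\sigma-d}}|g|_{\sigma'}$. The last assertion follows from the trace theorem and the case $f=a$.
\end{proof}

\subsection{Elliptic estimates}

\begin{lemma}\label{L:ell}
Let $P$ be one of the boundary operators $1$, $\nabla_N$, $\LB\nabla_N$, of order $q=0,1,3$ respectively. For $\max(2,q+1)\le\sigma\le3k+1$,
\begin{equation}\label{E:ell}
|\phi|_\sigma\les|\Delta\phi|_{\sigma-2}+|P\phi|_{\sigma-q}+|\phi|_{L^2}+|D\Phi|_{\sigma-1}|\nabla\phi|_{L^\infty}.
\end{equation}
The last term can be omitted if $\sigma-1\le d$. Moreover,
\begin{gather}
|v|_{3k}\les|\omega|_{3k-1}+|N\cdot\LB v|_{3k-2}+|v|_{L^2}+|D\Phi|_{3k-1}|\nabla v|_{L^\infty},\label{E:divcurl}\\
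|\zeta|_{H^{3k+1}}\les|\kappa|_{3k-\frac12}+h^{(1-n)/2}.\label{E:mc}
\end{gather}
For $2\le\sigma\le3k$ the following mapping properties hold.
\begin{enumerate}
\item[(i)] $f\mapsto\nabla f_\CH$ maps $\CB^\sigma$ to $\CB^{\sigma-1}$, and $\CB_h^\sigma$ to $\CB_h^{\sigma-1}$.
\item[(ii)] $F\mapsto\nabla\Delta^{-1}\nabla\cdot F$ maps $\CB^{\sigma-1}$ to itself.
\item[(iii)] $\nabla\Delta^{-1}$ maps $\CB^{3k-1}$ to $\CB^{3k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For constant coefficients in a half space, \eqref{E:ell} and \eqref{E:divcurl} hold without their last terms. They are the classical Dirichlet, Neumann and div--curl estimates, combined with the ellipticity of the Laplacian on the boundary.

Take a partition of unity on balls of a small radius $r$ independent of $h$, and freeze the coefficients at the centers. The coefficients are uniformly bounded in $C^{2k+1/4}$, so their oscillation on each ball is $O(r)$. By Moser's inequality, the sum of the errors in \eqref{E:ell} is at most
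\[
Cr|\phi|_\sigma+C_r\big(|\phi|_{\sigma-1}+|D\Phi|_{\sigma-1}|\nabla\phi|_{L^\infty}\big).
\]
If $\sigma-1\le d$, we use the H\"older norms of the coefficients instead, and the bracket is replaced by $|\phi|_{H^{\sigma-1/4}}$. In both cases we fix $r$ small and interpolate. This proves \eqref{E:ell}, and \eqref{E:divcurl} is proved in the same way.

On each face, $\kappa=-a^{ij}\p_{ij}\zeta+a^0$. Here $a^{ij}$ is uniformly elliptic, and $a^{ij}$ and $a^0$ are uniformly smooth functions of $(\alpha,\zeta,\p\zeta)$. The same argument gives
\[
|\zeta|_{H^{3k+1}}\les|\kappa|_{3k-\frac12}+|\zeta|_{H^{3k}}+h^{(1-n)/2},
\]
and \eqref{E:mc} follows by interpolation.

It remains to prove (i)--(iii). Every point of $\CM$ is within distance one of the boundary. So Poincar\'e's inequality, and with it the $H^1$ estimate for the Dirichlet problem, holds uniformly in $h$. The $H^1$ estimate remains true with the weight $e^{-c\operatorname{dist}(\cdot,x_0)}$, for a small $c$ and any $x_0$.

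The weighted estimate bounds the solution in $L^2$ on each unit ball by the H\"older norm of the data. Local Schauder estimates then give the H\"older bounds in (i)--(iii). The Sobolev bounds follow from \eqref{E:ell} with $P=1$. The last term there occurs only when $\sigma-1>d$, and in that case $|\nabla\phi|_{L^\infty}$ has just been bounded.
\end{proof}

\bigskip
\noindent{\bf Notation}

\smallskip\noindent
$Y,\nu,H,\rho$: the membrane, its normal, mean curvature and density.\\
$h$: the thickness parameter, with $\ep^2=h$.\\
$\CM=\Sigma\times[-1,1]$: the space of particle labels.\\
$u^a,v^a,p^a$: the approximate solution of order $K$.\\
$\zeta_\pm,w$: the errors in the two faces and in the velocity.\\
$\CW$: the relative potential energy.\\
$\Phi$: the parametrization of the rescaled fluid domain.\\
$\sS,E$: the rescaled Sobolev norm and the high order energy.\\
$\CB^\sigma,\CB_h^\sigma$: the classes defined in the proof of Proposition \ref{P:high}.

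\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.
\bibitem{AL} B. Alvarez-Samaniego, D. Lannes, Large time existence for 3D water-waves and asymptotics, Invent. Math. 171 (2008).
\bibitem{Br} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, Comm. PDE 25 (2000).
\bibitem{C1} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Finite time singularities for water waves with surface tension, J. Math. Phys. 53 (2012).
\bibitem{C2} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Finite time singularities for the free boundary incompressible Euler equations, Ann. of Math. 178 (2013).
\bibitem{Ci} M. Cirin\`a, Boundary controllability of nonlinear hyperbolic systems, SIAM J. Control 7 (1969).
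\bibitem{CS1} D. Coutand, S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, J. Amer. Math. Soc. 20 (2007).
\bibitem{CS2} D. Coutand, S. Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, Comm. Math. Phys. 325 (2014).
\bibitem{Eb} D. Ebin, The equations of motion of a perfect fluid with free boundary are not well posed, Comm. PDE 12 (1987).
\bibitem{GMS} P. Germain, N. Masmoudi, J. Shatah, Global existence for capillary water waves, Comm. Pure Appl. Math. 68 (2015).
\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).
\bibitem{HLY} Z. Hu, C. Luo, Y. Yao, Small scale creation for 2D free boundary Euler equations with surface tension, Ann. PDE 10 (2024).
\bibitem{IT} M. Ifrim, D. Tataru, The lifespan of small data solutions in two dimensional capillary water waves, Arch. Ration. Mech. Anal. 225 (2017).
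\bibitem{IP} A. Ionescu, F. Pusateri, Global regularity for 2D water waves with surface tension, Mem. Amer. Math. Soc. 256 (2018).
\bibitem{LW} C. P. Lee, T. G. Wang, A theoretical model for the annular jet instability, Phys. Fluids 29 (1986).
\bibitem{LS} P. G. LeFloch, K. Smoczyk, The hyperbolic mean curvature flow, J. Math. Pures Appl. 90 (2008).
\bibitem{LY} T. Luo, S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.
\bibitem{MS} C. Mehring, W. A. Sirignano, Nonlinear capillary wave distortion and disintegration of thin planar liquid sheets, J. Fluid Mech. 388 (1999).
\bibitem{MZZ} M. Ming, P. Zhang, Z. Zhang, Large time well-posedness of the three-dimensional capillary-gravity waves in the long wave regime, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{No} T. Notz, Closed hypersurfaces driven by mean curvature and inner pressure, Comm. Pure Appl. Math. 66 (2013).
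\bibitem{Sh} C. Shao, Long time behavior of a quasilinear hyperbolic system modelling elastic membranes, arXiv:2010.10663.
\bibitem{SZ1} J. Shatah, C. Zeng, Geometry and a priori estimates for free boundary problems of the Euler equation, Comm. Pure Appl. Math. 61 (2008).
\bibitem{SZ2} J. Shatah, C. Zeng, Local well-posedness for fluid interface problems, Arch. Ration. Mech. Anal. 199 (2011).
\bibitem{Ta} G. I. Taylor, The dynamics of thin sheets of fluid. II. Waves on fluid sheets, Proc. Roy. Soc. A 253 (1959).
\bibitem{Wa} X. Wang, Global regularity for the 3D finite depth capillary water waves, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Ya} S.-T. Yau, Review of geometry and analysis, Asian J. Math. 4 (2000).
\end{thebibliography}

\end{document}
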